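\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\head}[1]{\vskip 0.3cm\noindent{\bf #1}}
\newcommand{\finish}{\hfill\#\vskip 0.1cm}

\begin{document}

\title{\bf Chern Numbers of K\"ahler Manifolds\\ with Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract } We bound all Chern numbers of a compact K\"ahler manifold in terms of its dimension, its diameter and a lower bound for its holomorphic bisectional curvature. The volume may be arbitrarily small and the curvature arbitrarily large. For the Euler characteristic and $c_1^n$, it suffices to bound the orthogonal bisectional curvature and the holomorphic sectional curvature from below.

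\begin{center}{\large\bf 1. Introduction}\end{center}

The Frankel conjecture, settled by Mori \cite{Mori} and Siu--Yau \cite{SY}, characterizes the complex projective space by positivity of the bisectional curvature. Mok \cite{Mok} classified the compact K\"ahler manifolds on which this curvature is nonnegative. Gu and Zhang \cite{GZ} extended the classification to nonnegative orthogonal bisectional curvature, and showed that \emph{a compact K\"ahler manifold with positive orthogonal bisectional curvature has $c_1>0$.}

Once the lower bound is a negative number, a classification is out of the question, and one asks how much the curvature still restricts the manifold. The model in Riemannian geometry is Gromov's theorem \cite{Gr}: \emph{the dimension, the diameter and a lower bound for the sectional curvature bound the Betti numbers.} This paper concerns the corresponding question for K\"ahler manifolds and their characteristic numbers.

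\head{Definition 1.1} \emph{Let $(M^n,\omega)$ be a K\"ahler manifold, $n\geq2$, and let $\kappa\geq0$. For unit vectors $x,y$ of type $(1,0)$ consider the inequality
$$R(x,\bar x,y,\bar y)\geq-\kappa .$$
We write $BK\geq-\kappa$ if it holds for all $x,y$. We write $BK^\perp\geq-\kappa$ if it holds whenever $x\perp y$, and $H\geq-\kappa$ if it holds whenever $x=y$.}
\vskip 0.3cm

The last two conditions together do not give any pointwise lower bound for $BK$. For instance, let $n=2$ and let the nonzero components, up to the K\"ahler symmetries, be $R_{1\bar11\bar1}=R_{2\bar22\bar2}=8t$ and $R_{1\bar11\bar2}=R_{1\bar22\bar2}=t>0$. Then $BK^\perp\geq0$ and $H>0$, while $R(e_1,\bar e_1,\cdot,\cdot)$ has a negative eigenvalue proportional to $t$.

Earlier results on negative lower bounds mostly control the geometry in a second way. Fang \cite{Fa} and Huang \cite{Hu} studied almost nonnegative bisectional curvature under an upper curvature bound. Bamler, Cabezas-Rivas and Wilking \cite{BCW} replaced this by a lower volume bound. Their Ricci flow theorem gives finitely many diffeomorphism types when $BK\geq-1$, the diameter is bounded above and the volume is bounded below. Lee and Tam \cite{LT} treated noncollapsed manifolds with lower bounds on $BK^\perp$ and on the Ricci curvature. When there is neither an upper curvature bound nor a lower volume bound, we know of no earlier estimate even for the Euler characteristic in general dimension.

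The following examples show what can be expected.

\head{Example 1.2} (a) Let $\Sigma$ be a curve of genus $g\geq2$ with a metric of constant curvature. If $\PP^{n-1}$ is scaled to be small enough, then $\Sigma\times\PP^{n-1}$ has $BK^\perp\geq0$ \cite[Example 1.2]{GZ}. We may rescale the product to diameter $1$. Its Euler characteristic is $n(2-2g)$.

(b) The manifold $\PP(\mathcal O\oplus\mathcal O(k))$ over $\PP^{n-1}$ has a K\"ahler metric with $H>0$ \cite{AHZ}, which we may rescale to diameter $1$. Here $c_1^n=((n+k)^n-(n-k)^n)/k$, which is unbounded in $k$ when $n\geq3$.

(c) There are hyperbolic surfaces of genus $g$ and diameter $(1+o(1))\log g$ \cite{BCP}. Their products have $BK\geq-1$, and their Euler characteristics grow exponentially with the diameter.
\vskip 0.3cm

So neither $BK^\perp\geq0$ nor $H\geq0$ bounds the Chern numbers by itself, and any bound must be at least exponential in the diameter. We write $\chi(M)$ for the topological Euler characteristic. The main result is as follows.

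\head{Theorem 1.3} \emph{For each $n\geq2$ there is a constant $C(n)$ with the following properties. Let $(M^n,\omega)$ be a compact K\"ahler manifold with $\diam M\leq D$.}

(1) \emph{If $BK^\perp\geq-\kappa$ and $H\geq-\kappa$, then}
$$|\chi(M)|+|c_1(M)^n|\leq C(n)\,e^{n\sqrt\kappa D}.$$

(2) \emph{If $BK\geq-\kappa$, then every Chern number of $M$ satisfies
$$|c_{i_1}(M)\cdots c_{i_r}(M)|\leq C(n)\,e^{n\sqrt\kappa D},\qquad i_1+\cdots+i_r=n.$$
In particular, for given $n,\kappa$ and $D$ these manifolds lie in finitely many complex bordism classes.}
\vskip 0.3cm

The Riemannian analogue of (2) is false: manifolds of nonnegative sectional curvature can represent infinitely many oriented bordism classes in one dimension \cite{DT}. In low dimensions, part (1) yields the full analogue of Gromov's theorem for real coefficients.

\head{Corollary 1.4} \emph{Let $(M^n,\omega)$ be a compact K\"ahler manifold with $n\leq3$, $BK^\perp\geq-\kappa$, $H\geq-\kappa$ and $\diam M\leq D$. Then all Betti numbers and all Chern numbers of $M$ are bounded in terms of $\kappa D^2$.}
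\vskip 0.3cm

The estimate behind Theorem 1.3 also shows that positivity of the first Chern class survives a small amount of negative curvature.

\head{Theorem 1.5} \emph{There is $\varepsilon(n)>0$ such that a compact K\"ahler manifold $(M^n,\omega)$ with $\chi(M)\neq0$, $BK^\perp\geq-\kappa$, $H\geq-\kappa$ and $\kappa(\diam M)^2\leq\varepsilon(n)$ has $c_1(M)>0$.}
\vskip 0.3cm

For $n\geq4$ we do not bound all the Betti numbers, and we do not know whether (2) holds under the hypotheses of (1). Nor do we prove Fang's conjecture that simply connected manifolds of almost nonnegative bisectional curvature are diffeomorphic to Hermitian symmetric spaces.

The proof uses no flow. The two curvature bounds play separate roles. The bound on $H$ controls the Lelong numbers of all positive currents in the class $[\omega]$. The bound on $BK^\perp$ forces rational curves of small area to be free. Such curves sweep out smooth fibrations with Fano fibres, and an induction along these fibrations controls the Lelong numbers in the class $c_1(M)+N\kappa[\omega]$ for a constant $N=N(n)$. This bounds the volume of that class, which in turn dominates the Chern numbers.

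Several ingredients come from earlier work. The maximum principle in Lemma 2.1 is the one behind Liu's three-circle theorem \cite{Liu}; for a recent volume bound under $H>0$ see \cite{DS}. Domination of Chern numbers by $c_1^n$ and smoothness of extremal contractions appear in the work of Demailly, Peternell and Schneider \cite{DPS} on nef tangent bundles; see also \cite{SW}. Positivity of direct images was used to bound anticanonical volumes of Fano fibrations in \cite{CP}. We rely on the K\"ahler cone theorem, which follows from the preprints of Hacon--P\u aun \cite{HP} and Ou \cite{Ou} and builds on \cite{CH}.

Section 2 contains the estimates for Lelong numbers; the main one is Theorem 2.5. In Section 3 we deduce the results stated above.

\begin{center}{\large\bf 2. Some Results on Lelong Numbers and Rational Curves}\end{center}

Compact K\"ahler manifolds are assumed connected. We normalize so that $\omega(u,Ju)=|u|^2$ and $H$ is the sectional curvature of complex lines. The Ricci form $\rho$ then represents $2\pi c_1(M)$. Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. The Lelong number $\nu(\varphi,p)$ of a quasi-plurisubharmonic function is the largest $\nu$ such that $\varphi\leq\nu\log|z|^2+O(1)$ in coordinates centred at $p$.

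For a nef class $\alpha\in H^{1,1}(M,\R)$ with smooth representative $\theta$, define the \emph{width}
$$w(\alpha)=\sup\{\nu(\varphi,p):\ p\in M,\ \theta+dd^c\varphi\geq0\}.$$
Clearly $w(t\alpha)=t\,w(\alpha)$ for $t>0$. If $\beta-\alpha$ is nef, then $w(\alpha)\leq w(\beta)$. If $\pi$ is a surjective holomorphic submersion, then $w(\pi^*\alpha)\geq w(\alpha)$. On a point we set $w=0$.

For a map $f:\PP^1\to M$ we write $\alpha\cdot f=\int f^*\alpha$. A nonconstant holomorphic $f$ is \emph{free} if $f^*TM$ is globally generated. We use the same letter for a line bundle and for its first Chern class. We shall use four known results.

\vskip 0.2cm
\noindent(A) \emph{If $\alpha$ is a K\"ahler class on $M^n$, then $\alpha^n\leq w(\alpha)^n$.} This is Demailly's mass concentration theorem \cite[\S6]{De}; see \cite{To} for K\"ahler classes.

\vskip 0.2cm
\noindent(B) \emph{There is $W_d\geq1$ such that $w(-K_F)\leq W_d$ for every Fano manifold $F$ of dimension $d$.} Indeed, by \cite{KMM} there is $m=m(d)$ such that $-mK_F$ is very ample, and $(-K_F)^d$ is bounded. The Lelong numbers of a positive current in $-K_F$ are at most its degree $m^{d-1}(-K_F)^d$.

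\vskip 0.2cm
\noindent(C) \emph{If $\beta$ is a K\"ahler class on $M^n$, there are finitely many rational curves $\Gamma_i$, with $0<-(K_M+\beta)\cdot\Gamma_i\leq2n$, such that}
$$\overline{NA}(M)=\overline{NA}(M)_{K_M+\beta\geq0}+\sum_i\R_{\geq0}[\Gamma_i].$$
Here $\overline{NA}(M)$ is the closed cone of classes of positive closed currents of bidimension $(1,1)$, which is dual to the nef cone \cite{DP}. This is \cite[Theorem 0.5]{HP}; the conjecture assumed there is \cite[Theorem 1.1]{Ou}.

\vskip 0.2cm
\noindent(D) \emph{Let $\pi:M\to Y$ be a proper holomorphic submersion with $M$ K\"ahler and with connected fibres $F_y$. Let $e^{-\psi}$ be a smooth metric on $-K_{M/Y}$ with $dd^c\psi\geq0$, regarded as a family of volume forms on the fibres. Then $y\mapsto-\log\int_{F_y}e^{-\psi}$ is plurisubharmonic.} This is Berndtsson's theorem \cite[Theorem 1.2]{Be} for the line bundle $-K_{M/Y}$.

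\vskip 0.2cm
The next two lemmas translate the curvature hypotheses into statements about the class $[\omega]$.

\head{Lemma 2.1} \emph{Let $(M,\omega)$ be a compact K\"ahler manifold with $H\geq-\kappa$, $\kappa>0$, and $\diam M\leq D$. Then}
$$w([\omega])\leq\frac{2\pi}{\kappa}\big(\cosh(\sqrt\kappa D)-1\big).$$

\noindent{\bf Proof.} Put $s(r)=\sinh(\sqrt\kappa r)/\sqrt\kappa$ and $A(r)=2\pi\int_0^rs$. The right-hand side is $A(D)$. Suppose that $\omega+dd^c\varphi\geq0$ and $\nu(\varphi,p)>A(D)$. Choose $a$ and $\delta>0$ with $(1+\delta)A(D)<a<\nu(\varphi,p)$, and let $h$ be a primitive of
$$h'(r)=\frac{2\big(a-(1+\delta)A(r)\big)}{s(r)}.$$
Then $h'>0$ on $(0,D]$ and slightly beyond, $h(r)=a\log r^2+O(1)$ as $r\to0$, and
$$h''+\frac{s'}{s}h'=-4\pi(1+\delta).\eqno(2.1)$$
The function $\varphi-h(d(p,\cdot))$ is upper semicontinuous away from $p$ and tends to $-\infty$ at $p$. So it has a finite maximum at some point $q\neq p$.

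Let $\gamma:[0,r]\to M$ be a unit speed minimizing geodesic from $p$ to $q$, and put $u=\gamma'(r)$. For small $\tau>0$ the function $d_\tau=\tau+d(\gamma(\tau),\cdot)$ is smooth near $q$. It satisfies $d_\tau\geq d(p,\cdot)$, with equality at $q$. Hence $\varphi-h(d_\tau)$ has a local maximum at $q$, and therefore $\omega+dd^ch(d_\tau)\geq0$ at $q$. Evaluation on $(u,Ju)$ gives
$$0\leq1+\frac1{4\pi}\Big(h''(r)+h'(r)\Hess d_\tau(Ju,Ju)\Big).\eqno(2.2)$$
The field $J\gamma'$ is parallel, and the plane spanned by $\gamma'$ and $J\gamma'$ has curvature at least $-\kappa$. The index form of $s(t-\tau)J\gamma'(t)$ thus gives
$$\Hess d_\tau(Ju,Ju)\leq\frac{s'(r-\tau)}{s(r-\tau)}.$$
Letting $\tau\to0$ in (2.2) and using (2.1), we get $0\leq-\delta$, a contradiction.\finish

\head{Lemma 2.2} \emph{If $BK^\perp\geq-\kappa$, then every nonconstant holomorphic map $f:\PP^1\to M$ with $\kappa\int f^*\omega<2\pi$ is free.}

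\vskip 0.1cm
\noindent{\bf Proof.} Otherwise $f^*TM$ has a quotient line bundle $Q$ of degree at most $-1$. The composition $T\PP^1\to f^*TM\to Q$ vanishes, since $T\PP^1$ has larger degree than $Q$. So a unit vector $y$ orthogonal to the kernel of $f^*TM\to Q$ is orthogonal to $f'$. Curvature does not decrease in holomorphic quotients, so the curvature of $Q$ is at least $R(f',\overline{f'},y,\bar y)\geq-\kappa|f'|^2$. Thus $2\pi\deg Q\geq-\kappa\int f^*\omega>-2\pi$, a contradiction.\finish

From here to the end of the section no curvature assumption is made. We first construct a fibration from free curves. The chain construction is that of Campana \cite{Ca} and Koll\'ar--Miyaoka--Mori \cite{KMM}.

\head{Proposition 2.3} \emph{Let $M^n$ be a compact K\"ahler manifold, and let $c\in H_2(M,\R)$ be the class of a rational curve. Assume that}

(i) \emph{$c$ is not a sum of two or more classes of rational curves;}

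(ii) \emph{every holomorphic map $\PP^1\to M$ of class $c$ is free.}

\noindent\emph{Then there is a holomorphic submersion $\pi:M\to Y$ with connected fibres onto a compact K\"ahler manifold, $\dim Y<n$, with the following property. Every $\gamma\in H^{1,1}(M,\R)$ with $\gamma\cdot c=0$ equals $\pi^*\gamma_Y$ for some $\gamma_Y\in H^{1,1}(Y,\R)$, and $\gamma_Y$ is nef if $\gamma$ is.}

\vskip 0.1cm
\noindent{\bf Proof.} Let $\mathcal K$ be the space of holomorphic maps $\PP^1\to M$ of class $c$, modulo reparametrization. By (i) each such map is birational onto its image and no bubbling can occur. So $\mathcal K$ is compact, by Gromov compactness. By (ii) it is smooth, and the evaluation map $U\to M$ of the universal $\PP^1$-bundle $U\to\mathcal K$ is a submersion.

Put $\Lambda_1=U\times_{\mathcal K}U$. Let $\Lambda_k=\Lambda_1\times_M\cdots\times_M\Lambda_1$ be the space of chains of $k$ two-pointed curves, each starting where the previous one ends. It is a compact complex manifold, possibly disconnected. The initial and final points give submersions $s,t:\Lambda_k\to M$. For a chain $\lambda$ put
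$$G_\lambda=\operatorname{im}(ds,dt)_\lambda\subset T_{s(\lambda)}M\oplus T_{t(\lambda)}M,\qquad E_\lambda=dt(\ker ds_\lambda)\subset T_{t(\lambda)}M.$$
The linear relation $G_\lambda$ projects onto both summands, and $\dim G_\lambda=n+\dim E_\lambda$. Reversing a chain transposes the relation, and concatenating chains composes the relations. Let $d\geq1$ be the largest value of $\dim E_\lambda$ over all chains of all lengths. Call $\lambda$ \emph{maximal} if $\dim E_\lambda=d$. This is an open condition, and it is preserved by reversal.

\head{Claim 1.} \emph{Every point of $M$ is the final point of a maximal chain.}

Let $\Lambda$ be a component of some $\Lambda_k$ containing a maximal chain. Then $(s,t)(\Lambda)\subset M\times M$ is an irreducible analytic set of dimension $n+d$, and it maps onto the first factor. Its fibre over any point $p$ therefore has dimension at least $d$. This fibre is the image under $t$ of the manifold $\Lambda\cap s^{-1}(p)$. So $t$ has rank at least $d$ at some point of that manifold. This point is a maximal chain starting at $p$, and we reverse it.

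\head{Claim 2.} \emph{If $\lambda$ is maximal and $t(\mu)=t(\lambda)$, then $E_\mu\subset E_\lambda$.}

Let $\sigma$ be the concatenation of $\lambda$, the reverse of $\mu$, and $\mu$. The relation of the last two pieces together contains the identity, so $E_\sigma\supset E_\lambda$. Varying only the last piece shows that $E_\sigma\supset E_\mu$. Since $\dim E_\sigma\leq d$, the claim follows.

\vskip 0.2cm
By the two claims, the spaces $E_\lambda$ of maximal chains define a subbundle $E\subset TM$ of rank $d$. It is holomorphic, as one sees from local sections of $t$. Every curve in $\mathcal K$ is tangent to $E$.

\head{Claim 3.} \emph{$E$ is integrable. Its leaves are compact, and any two points of a leaf are joined by a chain of curves of $\mathcal K$ inside that leaf.}

Given $q\in M$, take a maximal chain $\lambda$ ending at $q$. Let $V$ be the connected component of $s^{-1}(s(\lambda))$ containing $\lambda$. The map $t|_V$ is everywhere tangent to $E$ and has constant rank $d$ near $\lambda$. So an integral manifold of $E$ passes through every point, and $E$ is integrable. The compact connected manifold $V$ maps holomorphically to the leaf $F$ through $q$, with generic rank $\dim F$. By Remmert's theorem $t(V)=F$. Thus $F$ is compact, and each of its points is joined to $s(\lambda)$ by a chain. These chains lie in $F$, because their curves are tangent to $E$.

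\vskip 0.2cm
Each leaf $F$ is thus a rationally chain connected compact K\"ahler manifold. Hence it is projective \cite{Ca}, it is simply connected, and $H^{2,0}(F)=0$ \cite[IV.3]{Ko}. By the Reeb stability theorem the leaves are the fibres of a holomorphic submersion $\pi:M\to Y$. If $\omega$ is a K\"ahler form on $M$, then $\pi_*(\omega^{d+1})$ is one on $Y$.

Suppose $\gamma\cdot c=0$. The curves of $\mathcal K$ inside $F$ form a proper family of irreducible curves whose chains connect $F$. So their classes span the space of numerical classes of curves on $F$ \cite[IV.3.13.3]{Ko}. Since $H^{2,0}(F)=0$, we get $\gamma|_F=0$. As $H^1(F,\R)=0$, the Leray spectral sequence gives $\gamma=\pi^*\gamma_Y$. The class $\gamma_Y$ has type $(1,1)$, because $\pi^*$ is injective and preserves types. Finally, if $\gamma$ is nef, then for every $\delta>0$ the class
$$\pi_*\big((\gamma+\delta[\omega])\cdot[\omega]^d\big)=\Big(\int_F\omega^d\Big)\gamma_Y+\delta\,\pi_*[\omega]^{d+1}$$
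is K\"ahler. So $\gamma_Y$ is nef.\finish

The next result carries widths and rational curves across such a fibration.

\head{Proposition 2.4} \emph{Let $\pi:M\to Y$ be a holomorphic submersion of compact K\"ahler manifolds whose fibres are Fano manifolds of dimension $d\geq1$. Let $\beta\in H^{1,1}(Y,\R)$, and assume that $\eta=-K_{M/Y}+\pi^*\beta$ is a K\"ahler class. Then}

(a) \emph{$\beta$ is a K\"ahler class;}

(b) \emph{$w(\eta)\leq2W_d\,\big(d+w(\beta)\big)$;}

(c) \emph{every nonconstant holomorphic map $f:\PP^1\to Y$ has a lift $\tilde f:\PP^1\to M$ with $\eta\cdot\tilde f\leq\beta\cdot f$.}

\vskip 0.1cm
\noindent{\bf Proof.} If $Y$ is a point, (b) follows from (B) and the rest is empty. Assume $\dim Y>0$. Choose a smooth form $\theta\in\beta$ and a smooth metric $e^{-\psi}$ on $-K_{M/Y}$ such that $\eta_0=dd^c\psi+\pi^*\theta$ is a K\"ahler form. For $\varphi$ with $\eta_0+dd^c\varphi\geq0$ put
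$$u_\varphi(y)=-\log\int_{F_y}e^{-\psi-\varphi}.$$
If $\varphi$ is smooth, we apply (D) over small balls, after adding a local potential of $\theta$ to the weight. This gives $\theta+dd^cu_\varphi\geq0$. A general $\varphi$ is a decreasing limit of smooth ones \cite{BK}. So in all cases
$$\text{either}\quad u_\varphi\equiv-\infty\qquad\text{or}\qquad\theta+dd^cu_\varphi\geq0.\eqno(2.3)$$

(a) Choose a K\"ahler form $\omega_Y$ so small that $\eta_0\geq\pi^*\omega_Y$. The same argument with $\theta-\omega_Y$ in place of $\theta$ gives $\theta+dd^cu_0\geq\omega_Y$.

(b) Let $\eta_0+dd^c\varphi\geq0$ and $\nu=\nu(\varphi,p)$, and put $\lambda=1/(2W_d)$. Since $\lambda<1$, we also have $\eta_0+dd^c(\lambda\varphi)\geq0$. Take a fibre $F$ on which $\varphi\not\equiv-\infty$. As $\eta|_F=-K_F$, the Lelong numbers of $\lambda\varphi|_F$ are at most $\frac12$ by (B). By Skoda's integrability theorem $e^{-\lambda\varphi}$ is integrable on $F$. Hence the second alternative in (2.3) holds for $u_{\lambda\varphi}$.

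Take coordinates $(z,y)$ centred at $p$ in which $\pi(z,y)=y$. We have $\varphi\leq\nu\log(|z|^2+|y|^2)+O(1)$. Integrating only over $|z|\leq|y|$, we find
$$\int_{F_y}e^{-\psi-\lambda\varphi}\geq c\,|y|^{2d-2\lambda\nu}$$
for small $y\neq0$ and some $c>0$. So $u_{\lambda\varphi}$ has Lelong number at least $\lambda\nu-d$ at $\pi(p)$. Thus $\lambda\nu-d\leq w(\beta)$, which is (b).

(c) Let $Z=\PP^1\times_YM$ and $L=-K_{Z/\PP^1}$. Since $L$ is relatively ample, $Z$ is projective. The fibres are rationally connected, so $Z\to\PP^1$ has sections \cite{GHS}. A section $\sigma$ gives a lift $\tilde f$ with
$$0<\eta\cdot\tilde f=L\cdot\sigma+\beta\cdot f.$$
Hence we can choose $\sigma$ with the integer $L\cdot\sigma$ as small as possible. It remains to show that $L\cdot\sigma\leq0$.

The space of sections through the point $\sigma(0)$ has dimension at least $\chi(\PP^1,\sigma^*T_{Z/\PP^1}(-1))=L\cdot\sigma$ at $\sigma$. If this number is positive, we apply Mori's bend-and-break argument. A nonconstant one-parameter family of such sections gives a rational map $\PP^1\times S\dashrightarrow Z$ over $\PP^1$, where $S$ is a smooth projective curve. It contracts $\{0\}\times S$, so by the rigidity lemma it is not a morphism. Resolving it, we find that $\sigma$ is numerically equivalent to another section $\sigma'$ plus a nonzero effective cycle contained in fibres. Then $L\cdot\sigma'<L\cdot\sigma$, a contradiction.\finish

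We can now prove the main estimate. Put $\ell_n=2^{n+3}n$.

\head{Theorem 2.5} \emph{For each $n\geq1$ there is $C_n$ with the following property. Let $\alpha$ be a K\"ahler class on a compact K\"ahler manifold $M^n$. Assume that $K_M+\alpha$ is nef, and that every nonconstant holomorphic map $f:\PP^1\to M$ with $\alpha\cdot f\leq\ell_n$ is free. Then}
$$w(\alpha)\leq C_n\big(1+w(K_M+\alpha)\big).$$

\noindent{\bf Proof.} We use induction on $n$ and distinguish two cases.

\head{Case 1.} \emph{$\alpha+2K_M$ is nef.}

Since $2(K_M+\alpha)=\alpha+(\alpha+2K_M)$, we have $w(\alpha)\leq2w(K_M+\alpha)$.

\head{Case 2.} \emph{$\alpha+2K_M$ is not nef.}

Then $K_M+\alpha/4$ is not nef either. So (C), applied with $\beta=\alpha/4$, gives a nonempty finite set of curves $\Gamma_i$. Put
$$T=\min_i\frac{\alpha\cdot\Gamma_i}{-K_M\cdot\Gamma_i}\in(0,4).$$
The class $\alpha+TK_M=T(K_M+\alpha/4)+(1-T/4)\alpha$ is nonnegative on every term of the decomposition in (C), so it is nef. The hypothesis of this case gives $T<2$, and the nefness of $K_M+\alpha$ gives $T\geq1$. A curve $\Gamma_i$ attaining the minimum satisfies $(1-T/4)(-K_M\cdot\Gamma_i)\leq2n$. Hence $-K_M\cdot\Gamma_i<4n$.

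Among the rational curves on which $\alpha+TK_M$ vanishes, choose one of least anticanonical degree, and let $c$ be its class. Then $\alpha\cdot c<8n\leq\ell_n$, so (ii) of Proposition 2.3 holds. Suppose $c$ were a sum of several classes of rational curves. The nef class $\alpha+TK_M$ would vanish on each of them, so each would have positive anticanonical degree smaller than that of $c$. This is impossible, so (i) holds too.

Let $\pi:M\to Y$ be the resulting fibration, with fibres of dimension $d$, and let $m=\dim Y<n$. The nef class $K_M+\alpha/T$ is the pull-back of a nef class on $Y$. We write the latter as $K_Y+\beta$, so that
$$K_M+\frac\alpha T=\pi^*(K_Y+\beta),\qquad\frac\alpha T=-K_{M/Y}+\pi^*\beta.\eqno(2.4)$$
In particular the fibres are Fano, and Proposition 2.4 applies with $\eta=\alpha/T$. It shows that $\beta$ is K\"ahler and that
$$w(\alpha)\leq4W_d\big(d+w(\beta)\big).\eqno(2.5)$$
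If $m=0$ we are done.

If $m>0$, we check that $(Y,\beta)$ satisfies the hypotheses of the theorem. We already know that $K_Y+\beta$ is nef. Let $f:\PP^1\to Y$ be nonconstant with $\beta\cdot f\leq\ell_m$. By Proposition 2.4(c) it has a lift with $\alpha\cdot\tilde f\leq2\ell_m\leq\ell_n$. So $\tilde f$ is free. Since $f^*TY$ is a quotient of $\tilde f^*TM$, the map $f$ is free as well. The induction hypothesis now gives
$$w(\beta)\leq C_m\big(1+w(K_Y+\beta)\big).\eqno(2.6)$$
Finally, (2.4) and $T\geq1$ give
$$w(K_Y+\beta)\leq w(K_M+\alpha/T)\leq w(K_M+\alpha).$$
Together with (2.5) and (2.6), this proves the theorem.\finish

\begin{center}{\large\bf 3. The Proof of the Main Theorem}\end{center}

In this section $C$ and $c$ denote positive constants depending only on $n$.

\head{Proof of Theorem 1.3.} We may assume $\kappa>0$, since the case $\kappa=0$ follows by letting $\kappa\to0$. In both parts we have $BK^\perp\geq-\kappa$ and $H\geq-\kappa$. Hence $\rho\geq-n\kappa\omega$, and
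$$\hat\rho=\rho+(n+1)\kappa\omega$$
is a K\"ahler form. We first bound its volume and then compare it with the Chern forms.

\head{Claim 1.} \emph{$\int_M\hat\rho^{\,n}\leq Ce^{n\sqrt\kappa D}$.}

Put $N=\ell_n+n$ and $\alpha=c_1(M)+N\kappa[\omega]$. This class contains the form $\rho/2\pi+N\kappa\omega>\ell_n\kappa\omega$, so it is K\"ahler. A nonconstant map $f:\PP^1\to M$ with $\alpha\cdot f\leq\ell_n$ has $\kappa\int f^*\omega<1$, so it is free by Lemma 2.2. Moreover $K_M+\alpha=N\kappa[\omega]$ is K\"ahler. Theorem 2.5 and Lemma 2.1 give
$$w(\alpha)\leq C_n\Big(1+2\pi N\big(\cosh(\sqrt\kappa D)-1\big)\Big)\leq Ce^{\sqrt\kappa D}.$$
The class $2\pi\alpha-[\hat\rho]$ is a positive multiple of $[\omega]$. So by (A),
$$\int_M\hat\rho^{\,n}\leq(2\pi)^n\alpha^n\leq(2\pi)^nw(\alpha)^n\leq Ce^{n\sqrt\kappa D}.$$

\vskip 0.1cm
Now fix a point of $M$, and choose a unitary frame $\{e_i\}$ in which $\hat\rho$ is diagonal, with eigenvalues $\lambda_i\geq\kappa$. The tensor
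$$\hat R_{i\bar jk\bar l}=R_{i\bar jk\bar l}+\kappa(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})$$
has the K\"ahler symmetries, and its Ricci form is $\hat\rho$. Its orthogonal bisectional and holomorphic sectional curvatures are nonnegative. Since $\lambda_i=\sum_k\hat R_{i\bar ik\bar k}$, it follows that
$$0\leq\hat R_{i\bar ik\bar k}\leq\min(\lambda_i,\lambda_k)\quad\text{for all }i,k.\eqno(3.1)$$

\head{Claim 2.} \emph{$|R_{i\bar jk\bar l}|\leq C(\lambda_i\lambda_j\lambda_k\lambda_l)^{1/4}$.}

For $z\in\mathbb C^n$ put $x=\sum_i\lambda_i^{-1/4}z_ie_i$ and $P(z)=\hat R(x,\bar x,x,\bar x)$. This is a nonnegative polynomial of bidegree $(2,2)$. By (3.1), its mean over a torus $|z_i|=r_i\leq1$ is
$$\sum_i\frac{\hat R_{i\bar ii\bar i}}{\lambda_i}\,r_i^4+2\sum_{i\neq k}\frac{\hat R_{i\bar ik\bar k}}{\sqrt{\lambda_i\lambda_k}}\,r_i^2r_k^2\leq2n^2.$$
So the $L^1$ norm of $P$ on the unit polydisc is at most $C$. All norms on the space of such polynomials are equivalent, so the coefficients of $P$ are bounded by $C$. These coefficients are positive integer multiples of $\hat R_{i\bar jk\bar l}(\lambda_i\lambda_j\lambda_k\lambda_l)^{-1/4}$. This proves the claim for $\hat R$. It follows for $R$, because every $\lambda_i\geq\kappa$.

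\head{Claim 3.} \emph{If $BK\geq-\kappa$, then $|R_{i\bar jk\bar l}|\leq C(\lambda_i\lambda_j)^{1/2}$.}

In this case $\hat R$ has nonnegative bisectional curvature. Completing a unit vector $y$ to a unitary frame, we see that the Hermitian form $\hat R(\cdot,\cdot,y,\bar y)$ lies between $0$ and the Ricci tensor of $\hat R$. So $|\hat R(e_i,\bar e_j,y,\bar y)|\leq(\lambda_i\lambda_j)^{1/2}$. We polarize in $y$ and again use $\lambda_i\geq\kappa$.

\vskip 0.2cm
A product of Chern forms of total degree $2n$ equals $\omega^n$ times a universal linear combination of monomials
$$\prod_{a=1}^nR_{i_a\bar j_ak_a\bar l_a},$$
in which $(i_a)$ and $(j_a)$ are permutations of $1,\dots,n$. If $BK\geq-\kappa$, Claim 3 bounds each monomial by $C\lambda_1\cdots\lambda_n$. Since $\hat\rho^{\,n}=\lambda_1\cdots\lambda_n\,\omega^n$, every Chern number is at most $C\int_M\hat\rho^{\,n}$ in absolute value. Claim 1 then gives the inequality in (2). Chern numbers are integers and determine the complex bordism class, so the finiteness statement follows.

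For (1), recall that the form $c_n$ is a constant times the determinant of the curvature matrix. In its monomials $(k_a)$ and $(l_a)$ are permutations too. So Claim 2 already bounds each of them by $C\lambda_1\cdots\lambda_n$, and
$$|\chi(M)|\leq C\int_M\hat\rho^{\,n}.\eqno(3.2)$$
The eigenvalues of $\rho$ satisfy $|\lambda_i-(n+1)\kappa|\leq(n+1)\lambda_i$, so the same bound holds for $|c_1(M)^n|$. Claim 1 completes the proof of Theorem 1.3.\finish

\head{Proof of Corollary 1.4.} We use the following theorem of Gallot and Li; see \cite{Ber}. Let a compact Riemannian manifold have $\mathrm{Ric}\geq-K$ and diameter at most $D$. Let $\nabla^*\nabla+\mathcal R$ act on a Hermitian or Euclidean vector bundle with a metric connection, where $\mathcal R\geq-K$. Then the dimension of its kernel is bounded in terms of the dimension of the manifold, the rank of the bundle and $KD^2$.

On $(p,0)$-forms the Weitzenb\"ock term involves only the Ricci curvature, which is at least $-n\kappa$. On a real $(1,1)$-form with eigenvalues $a_i$, the associated quadratic form is a positive multiple of $\sum_{i<j}R_{i\bar ij\bar j}(a_i-a_j)^2$. This involves only $BK^\perp$, as observed in \cite[Theorem 2.1]{GZ}. So $h^{p,0}$ and $h^{1,1}$ are bounded, and hence so are $b_1$, $b_2$ and $\chi(\mathcal O_M)$.

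For $n=2$ this accounts for all Betti numbers, and the Chern numbers are $c_1^2$ and $c_2=\chi(M)$. For $n=3$ we have $b_3=2-2b_1+2b_2-\chi(M)$, and the Chern numbers are $c_1^3$, $c_3=\chi(M)$ and $c_1c_2=24\chi(\mathcal O_M)$. In both cases Theorem 1.3(1) gives the remaining bounds.\finish

\head{Proof of Theorem 1.5.} Rescale so that $\diam M=1$. We may take $\kappa=\varepsilon\leq1$, with $\varepsilon$ small depending only on $n$. Lemma 2.1 gives $w([\omega])\leq4$.

Put $\alpha=c_1(M)+[\omega]$. For small $\varepsilon$ the class $\alpha-\frac12[\omega]$ is K\"ahler. Maps with $\alpha\cdot f\leq\ell_n$ thus have area at most $2\ell_n$, and they are free by Lemma 2.2. By Theorem 2.5 there is $W=W(n)\geq1$ with $w(\alpha)\leq W$. By (A), $\alpha^n\leq W^n$.

Put $\beta=[\hat\rho]/2\pi$. Since $\chi(M)\neq0$, (3.2) gives $\beta^n\geq c$. The class $\alpha-\beta$ is K\"ahler for small $\varepsilon$, so $\beta^{n-1}\cdot[\omega]\leq2\alpha^n\leq2W^n$. By Popovici's theorem \cite{Po}, a difference $\beta-\gamma$ of nef classes is big whenever $\beta^n>n\beta^{n-1}\cdot\gamma$. Hence $\beta-t[\omega]$ is big for some $t=t(n)>0$. Every positive current in this class has Lelong numbers at most $w(\alpha)\leq W$.

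Put $\lambda=1/(2W)$. Then
$$\lambda(\beta-t[\omega])+(1-\lambda)\beta=c_1(M)-\tau[\omega],\qquad\tau=\lambda t-\frac{(n+1)\varepsilon}{2\pi},\eqno(3.3)$$
and $\tau\geq\lambda t/2$ for small $\varepsilon$. So $c_1(M)$ contains a K\"ahler current whose Lelong numbers are at most $\frac12$. It follows that $M$ is Moishezon, hence projective, and Nadel's vanishing theorem gives $H^2(M,\mathcal O_M)=0$.

All the classes in (3.3) are therefore classes of $\R$-divisors. Represent $\beta-t[\omega]$ by an effective $\R$-divisor $\Delta_1$; its multiplicities are at most $W$. Represent the ample class $\beta$ by an effective $\R$-divisor $\Delta_2$ with multiplicities at most $\frac14$. Then $\Delta=\lambda\Delta_1+(1-\lambda)\Delta_2$ has multiplicity less than $1$ at every point, so $(M,\Delta)$ is klt. By (3.3), $-(K_M+\Delta)$ has the ample class $\tau[\omega]$.

By the cone theorem \cite[Theorem 1.1]{Fu}, the closed cone of curves is generated by finitely many rational curves $\Gamma$ with $\tau\int_\Gamma\omega\leq2n$. For small $\varepsilon$ these curves are free by Lemma 2.2, so $-K_M\cdot\Gamma\geq2$. Kleiman's criterion shows that $-K_M$ is ample.\finish

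\end{document}
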